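\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,amsthm}
\usepackage{enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Adm}{\mathfrak{S}}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{corollaryletter}[theoremletter]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Bounded orbit equivalence for distal and finite-rank $\Z^d$-actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for $d\geq2$, the free ergodic $\Z^d$-actions which are distal, or of finite rank with cubic towers, all lie in a single bounded orbit equivalence class, and that this class is comeagre. In particular it contains every free odometer, which settles the remaining case of a problem of Naryshkin and Petrakos. We also show that the product of any of these actions with a Bernoulli shift is boundedly orbit equivalent to that shift.
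\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Dye~\cite{Dye} and Ornstein--Weiss~\cite{OW80}, the orbits of a free ergodic probability-measure-preserving (p.m.p.) action of $\Z^d$ carry no information about the action. Quantitative orbit equivalence~\cite{DKLMT} asks how much is recovered when the geometry of the orbits is taken into account. This paper is about the most restrictive condition of this kind, in which orbits have to be identified by uniformly bi-Lipschitz maps.

An orbit equivalence between free p.m.p.\ $\Z^d$-actions $T$ on $(X,\mu)$ and $S$ on $(Y,\nu)$ is a measure isomorphism $\Phi\colon X\to Y$ sending orbits onto orbits. Its cocycles are defined almost everywhere by
\[
\Phi(T^vx)=S^{c_T(v,x)}\Phi(x)\quad\text{and}\quad\Phi^{-1}(S^vy)=T^{c_S(v,y)}\Phi^{-1}(y).
\]

\begin{definition}
The actions $T$ and $S$ are \emph{boundedly orbit equivalent} if $\Phi$ can be chosen so that $c_T(v,\cdot)$ and $c_S(v,\cdot)$ are essentially bounded for each $v\in\Z^d$. They are \emph{$L^1$ orbit equivalent} if these maps can be made integrable. They are \emph{sub-$L^1$ orbit equivalent} if, for each increasing sublinear $\omega\colon\R_+\to\R_+$, the maps $\omega(|c_T(v,\cdot)|)$ and $\omega(|c_S(v,\cdot)|)$ can be made integrable.
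\end{definition}

For $d=1$ the first two notions are as rigid as they can be.

\begin{theorem*}[Belinskaya~\cite{Bel}]
Free ergodic $\Z$-actions which are $L^1$ orbit equivalent are isomorphic, up to reversing time in one of them.
\end{theorem*}

Flexibility appears immediately below this threshold. Naryshkin and Petrakos~\cite{NP} showed that all free $\Z$-odometers are sub-$L^1$ orbit equivalent, and Correia and Petrakos~\cite{CP} extended this to all rank-one transformations.

Much less is known for $d\geq2$. Entropy is an invariant of $L^1$ orbit equivalence by a theorem of Austin~\cite{Aus}. On the other hand, Fieldsteel and Friedman~\cite{FF} proved that each free ergodic action is boundedly orbit equivalent to a mixing one, so Belinskaya's theorem fails. Their construction imposes properties on the new action but does not prescribe its isomorphism type. For prescribed actions, Naryshkin and Petrakos asked whether a $\Z^n$-odometer and a $\Z^m$-odometer are always sub-$(L^{m/n},L^{n/m})$ orbit equivalent~\cite[Problem~3.6]{NP}. Jiao~\cite{Jiao} gave a negative answer for $m\neq n$ and left open the case $m=n$, namely whether any two free $\Z^d$-odometers are sub-$L^1$ orbit equivalent.

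Our main result answers this question positively, with bounded cocycles and for a much larger class of actions.

\begin{theoremletter}\label{TheoremA}
Let $d\geq2$. Any two free ergodic $\Z^d$-actions, each of which is distal or has positive local rank, are boundedly orbit equivalent.
\end{theoremletter}

Distal actions include odometers, rotations of compact abelian groups and nilsystems. Local rank is understood with respect to cubic towers, and it is positive for the actions of rank one or finite rank with such towers; see Section~\ref{sec:Prel}. The bound we obtain is universal: both cocycles satisfy $|c(v,x)|\leq256|v|$ in the maximum norm.

For $d=1$, conjugacy classes are meagre, and hence so are $L^1$ orbit equivalence classes. This too changes in higher rank.

\begin{theoremletter}\label{TheoremB}
Let $d\geq2$. In the space of p.m.p.\ $\Z^d$-actions on a non-atomic standard probability space, with the weak topology, the free actions which are boundedly orbit equivalent to the dyadic odometer form a comeagre set.
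\end{theoremletter}

The closest precedents of Theorem~\ref{TheoremA} belong to the theory of Kakutani equivalence. Feldman and Nadler~\cite{FN} developed this theory for zero entropy $\R^d$-flows, using bi-Lipschitz time changes (see also~\cite{KKVW}), and del Junco and Rudolph~\cite{dJR} introduced it for $\Z^d$-actions. Johnson and \c{S}ahin~\cite{JS1,JS2,JS3} proved the corresponding loosely Bernoulli property for finite-rank actions with suitable tower shapes and for isometric extensions. However, the time changes of~\cite{FN} need not preserve volume along orbits, and the cocycles of a Kakutani equivalence are only controlled asymptotically, on sets of large measure. Already for $d=1$, all odometers are Kakutani equivalent, while no two non-isomorphic ones are boundedly orbit equivalent.

To prove the theorem, we compare orbit names by means of bi-Lipschitz permutations of a cube which fix its boundary and are locally translations at most points. This is a variant of the $\bar f$-distance of Feldman~\cite{Fel} and Katok~\cite{Kat}, and we estimate it with the nesting idea of Ornstein, Rudolph and Weiss~\cite{ORW}, which is also behind~\cite{JS1,JS2,JS3}. The orbit equivalence is a limit of rearrangements of Rokhlin towers, as in~\cite{FF}, where each stage reproduces the preceding one on most blocks, as in~\cite{NP,CP}. The main point is that Lipschitz constants must not multiply from one scale to the next. In dimension at least two, commutators of shears translate the core of a cube while distorting only a thin corridor around it. By nesting such moves so that corridors never overlap, we keep the same constant at all scales.

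The same moves give a result in positive entropy.

\begin{theoremletter}\label{TheoremC}
Let $d\geq2$, let $T$ be an action as in Theorem~\ref{TheoremA}, and let $\beta$ be a non-trivial Bernoulli shift of $\Z^d$. Then $T\times\beta$ and $\beta$ are boundedly orbit equivalent. Consequently, entropy is a complete invariant of bounded orbit equivalence among all actions of the form $T$, $\beta$ or $T\times\beta$.
\end{theoremletter}

Finally, consider actions of different ranks. For $\alpha,\varepsilon>0$ and $k\geq1$, let $\varpi^{(k)}_{\alpha,\varepsilon}$ be a non-decreasing function equal to
\[
\frac{t^\alpha}{\log t\cdot\log^{(2)}t\cdots\log^{(k)}t\cdot(\log^{(k)}t)^{\varepsilon}}
\]
for large $t$, where $\log^{(j)}$ is the $j$-fold iterated logarithm. Jiao constructed an orbit equivalence from the dyadic $\Z^n$-odometer to the dyadic $\Z^m$-odometer whose two cocycles are respectively $\varpi^{(k)}_{m/n,\varepsilon}$-integrable and $\varpi^{(k)}_{n/m,\varepsilon}$-integrable, for all $k$ and $\varepsilon$~\cite[Theorem~1.6]{Jiao}. Whether this holds for arbitrary free odometers is~\cite[Question~1.8]{Jiao}. Since these conditions are unaffected by composing on either side with a bounded orbit equivalence, Theorem~\ref{TheoremA} answers the question when both ranks are at least two.

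\begin{corollaryletter}
Let $m,n\geq2$. Between any $\Z^n$-action and any $\Z^m$-action as in Theorem~\ref{TheoremA}, there is an orbit equivalence which is $(\varpi^{(k)}_{m/n,\varepsilon},\varpi^{(k)}_{n/m,\varepsilon})$-integrable for all $k\geq1$ and $\varepsilon>0$.
\end{corollaryletter}

Section~\ref{sec:Prel} fixes notation and recalls the classes of actions involved. Theorem~\ref{TheoremA} is proved in Section~\ref{sec:ProofA}, Theorem~\ref{TheoremB} in Section~\ref{sec:Generic}, and Theorem~\ref{TheoremC} in Section~\ref{sec:Bernoulli}.

\section{Preliminaries on \texorpdfstring{$\Z^d$}{Zd}-actions}\label{sec:Prel}

\textbf{Cubes and towers.} From now on $d\geq2$, and $|\cdot|$ denotes both the maximum norm on $\Z^d$ and the cardinality of a set. We write $F_k=\{0,\dots,k-1\}^d$, and a \emph{cube} of side $k$ is a translate of $F_k$. For a cube $Q$, we let $Q^{+s}$ be the set of points at distance at most $s$ from $Q$, and we put $Q^\circ=\{v\mid \{v\}^{+1}\subset Q\}$. A bijection of $\Z^d$ is \emph{$L$-bi-Lipschitz} if it and its inverse are $L$-Lipschitz. This only needs to be checked on pairs of points at distance one.

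Actions are p.m.p.\ actions of $\Z^d$ on standard probability spaces, which may have atoms if the action is not free. A \emph{partition} is a measurable map to a finite set. We write
\[
A_kh=\frac1{k^d}\sum_{v\in F_k}h\circ T^v,
\]
so that $A_kh\to\int h$ in $L^1$ when $T$ is ergodic. A set $B\subset X$ is a \emph{base} for $F_k$ if the sets $T^vB$, $v\in F_k$, are pairwise disjoint. These sets are the levels of a \emph{tower}. By the Rokhlin lemma~\cite{OW80,OW87}, a free action has, for every $k$, such towers of measure arbitrarily close to $1$.

\textbf{Local rank.} An ergodic action $T$ has \emph{positive local rank} if there is $a>0$ with the following property. For every partition $P$ and every $\varepsilon>0$, there are arbitrarily large $k$, a base $B$ for $F_k$ with $k^d\mu(B)\geq a$, and a word $(w_v)_{v\in F_k}$ such that
\begin{equation}\label{eq:localrank}
|\{v\in F_k\mid P(T^vx)\neq w_v\}|\leq\varepsilon k^d\quad\text{for all }x\in B.
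\end{equation}
Suppose that $T$ has rank at most $r$ with cubic towers. This means that every partition can be approximated arbitrarily well by maps which are constant on the levels of at most $r$ disjoint towers, of arbitrarily large sides and of total measure arbitrarily close to $1$. One of these towers has measure at least $1/(2r)$, so Markov's inequality shows that $T$ has positive local rank, with $a=1/(4r)$. Boxes of bounded aspect ratio could be used instead of cubes, since such a box contains a cube filling a definite proportion of it.

\textbf{Distal actions.} Let $K$ be a compact metrizable group with Haar probability measure $m_K$, and let $c\colon\Z^d\times X\to K$ be a cocycle for $T$. The associated \emph{compact group extension} is the action $(x,g)\mapsto(T^vx,c(v,x)g)$ on $(X\times K,\mu\otimes m_K)$. Replacing the fibre by a homogeneous space $K/L$ gives an \emph{isometric extension}. An ergodic isometric extension of $T$ is always a factor of an ergodic compact group extension of $T$; see~\cite{Zim} or~\cite[Chapter~9]{Gla}. An ergodic action is \emph{distal} if it is reached from the one-point action by a countable transfinite sequence of isometric extensions and inverse limits.

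Ergodic rotations of compact abelian groups, and odometers in particular, are compact group extensions of a point. We denote by $O$ the \emph{dyadic odometer}, the action of $\Z^d$ by addition on $\Z_2^d$, where $\Z_2$ is the group of $2$-adic integers. Haar measure is its only invariant probability measure.

\textbf{Rearrangements.} All our orbit equivalences are obtained by changing the action and keeping the space.

\begin{definition}
Let $T$ be a free action on $(X,\mu)$. A \emph{rearrangement} of $T$ is an action $S$ on $(X,\mu)$ of the form $S^vx=T^{c(v,x)}x$, where $c(\cdot,x)$ is a $16$-bi-Lipschitz bijection of $\Z^d$ for almost every $x$.
\end{definition}

The identity of $X$ is then a bounded orbit equivalence between $S$ and $T$. For example, let $\theta$ be an automorphism of $(X,\mu)$ which preserves each orbit and is $16$-bi-Lipschitz on it, orbits being identified with $\Z^d$ through $T$. Then $\theta^{-1}T\theta$ is a rearrangement. For two actions on $(X,\mu)$ we set
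\[
\Delta(S,S')=\mu\{x\mid S^ex\neq S'^ex\text{ for some }e\text{ with }|e|\leq1\}.
\]
As $v$ is a sum of $|v|$ vectors of norm one, we have
\begin{equation}\label{eq:Delta}
\mu\{x\mid S^vx\neq S'^vx\}\leq|v|\,\Delta(S,S').
\end{equation}

\begin{lemma}\label{lem:limit}
Let $(S_n)$ be rearrangements of $T$ with $\sum_n\Delta(S_n,S_{n+1})<\infty$. Then $S_n^vx$ is eventually constant for every $v$ and almost every $x$, and the limit defines a rearrangement $S$ of $T$.
\end{lemma}

\begin{proof}
The first claim follows from~\eqref{eq:Delta} and the Borel--Cantelli lemma. Since $\mu\{S_n^v\neq S^v\}\to0$, the maps $S^v$ preserve $\mu$ and satisfy $S^uS^v=S^{u+v}$. The map $c(\cdot,x)$ is a pointwise limit of $16$-bi-Lipschitz bijections fixing $0$, so it satisfies the same inequalities. It is onto because the preimages of a given $w$ under these bijections stay in the finite ball of radius $16|w|$.
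\end{proof}

\section{Proof of Theorem~\ref{TheoremA}}\label{sec:ProofA}

\subsection{Preliminary work on permutations of cubes}

For a cube $Q$, let $\Adm(Q)$ be the finite set of $16$-bi-Lipschitz permutations of $\Z^d$ which fix every point outside $Q^\circ$. A permutation $\pi$ is \emph{rigid at} $v$ if $\pi(v+e)=\pi(v)+e$ whenever $|e|\leq1$. It is \emph{rigid on} a cube $Q$ if it is rigid at each point of $Q$, or equivalently if it agrees with a translation on $Q^{+1}$. We write $\pi^{[b]}(v)=b+\pi(v-b)$.

The set $\Adm(Q)$ is not a group, but it is stable under the following kind of composition.

\begin{lemma}\label{lem:gluing}
Let $\pi$ be a $16$-bi-Lipschitz permutation of $\Z^d$ which is rigid on each member of a family $(Q_i)$ of pairwise disjoint cubes. Let $\rho_i\in\Adm(Q_i)$ and $\rho=\prod_i\rho_i$. Then $\pi\rho$ is $16$-bi-Lipschitz, and it is rigid at each $v\in Q_i$ at which $\rho_i$ is rigid. If moreover $\pi\in\Adm(Q)$ and all the $Q_i$ lie in $Q$, then $\pi\rho\in\Adm(Q)$.
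\end{lemma}

\begin{proof}
Let $|u-v|=1$. If one of $u,v$ lies in some $Q_i^\circ$, then both lie in $Q_i$, where $\pi\rho$ is $\rho_i$ followed by a translation. Otherwise $\rho$ fixes both points. In either case $|\pi\rho(u)-\pi\rho(v)|\leq16$. The same argument applies to
\[
(\pi\rho)^{-1}=\pi^{-1}\prod_i\pi\rho_i^{-1}\pi^{-1},
\]
since $\pi^{-1}$ is rigid on the disjoint cubes $\pi(Q_i)$ and $\pi\rho_i^{-1}\pi^{-1}\in\Adm(\pi(Q_i))$. For $j\neq i$, the set $Q_i^{+1}$ does not meet $Q_j^\circ$, so $\rho=\rho_i$ on $Q_i^{+1}$. This gives the claim about rigidity. The last claim holds because $Q_i^\circ\subset Q^\circ$.
\end{proof}

The next lemma is the only place where the assumption $d\geq2$ is used.

\begin{lemma}\label{lem:corridor}
For every $\varepsilon\in(0,1)$ there is $\delta\in(0,1)$ such that, for all large enough $k$, there is a cube $F_k'$ with $(F_k')^{+1}\subset F_k$ and the following properties:
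\begin{itemize}
\item $|F_k'|\geq(1-\varepsilon)k^d$;
\item for every $t\in\Z^d$ with $|t|\leq\delta k$, some $\tau_t\in\Adm(F_k)$ satisfies $\tau_t(v)=v+t$ on $(F_k')^{+1}$.
\end{itemize}
\end{lemma}

We call $F'_k$ the \emph{$\varepsilon$-core}, or simply the \emph{core}, of $F_k$.

\begin{proof}
Choose an integer $M>9d$ with $(1-9d/M)^d\geq1-\varepsilon$. Set $\delta=M^{-2}$, let $k\geq8M$, and put $m=\lceil k/M\rceil$.

We first claim that if $R$ is a cube with $R^{+3m}\subset F_k$, if $s$ is an integer with $|s|\leq\delta k$, and if $1\leq j\leq d$, then some $\sigma\in\Adm(R^{+3m})$ agrees on $R$ with the translation by $se_j$. Permuting coordinates, we may assume $j=2$. Write $v=(v_1,\hat v)\in\Z\times\Z^{d-1}$ and $R=I\times\hat R$. Note that $M|s|\leq m$. Define
\begin{align*}
g(\hat v)&=\operatorname{sign}(s)\min\big\{M|s|,\ (2m-\dist(\hat v,\hat R))_+\big\},\\
h(v_1)&=\min\big\{\lfloor v_1/M\rfloor_+,\ (2m-\dist(v_1,I))_+\big\},
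\end{align*}
where $x_+=\max\{x,0\}$. These functions are integer-valued, $1$-Lipschitz and bounded by $m$ in absolute value. Within distance $m$ of $\hat R$ we have $g=Ms$, and within distance $m$ of $I$ we have $h(v_1)=\lfloor v_1/M\rfloor$. They vanish at distance at least $2m$ from $\hat R$ and $I$ respectively. The shears
\[
U(v)=v+g(\hat v)e_1\quad\text{and}\quad V(v)=v+h(v_1)e_2
\]
are $2$-bi-Lipschitz permutations, so $\sigma=V^{-1}U^{-1}VU$ is $16$-bi-Lipschitz.

Let $v\in R$. Then $U$ adds $Mse_1$. Next $V$ adds $h(v_1+Ms)e_2$, which keeps us in the region where $g=Ms$, so $U^{-1}$ subtracts $Mse_1$. Hence
\[
\sigma(v)=v+\big(h(v_1+Ms)-h(v_1)\big)e_2=v+se_2.
\]
If $\dist(v_1,I)\geq3m$, then $V$ fixes both $v$ and $U(v)$. If $\dist(\hat v,\hat R)\geq3m$, then $U$ fixes both $v$ and $V(v)$. In both cases $\sigma(v)=v$, which proves the claim.

Now let $R_0$ be the cube with $R_0^{+4dm}=F_k$, and put $R_j=R_0^{+4jm}$. The side of $R_0$ is $k-8dm\geq(1-9d/M)k$, so $F_k'=R_0$ has the required size. Given $t=(t_1,\dots,t_d)$, the claim provides $\sigma_j\in\Adm(R_j)$ which translates $R_{j-1}^{+m}$ by $t_je_j$. By Lemma~\ref{lem:gluing} and induction, $\sigma_j\cdots\sigma_1\in\Adm(R_j)$. In particular this product maps $R_0^{+1}$ into $R_j$, where $\sigma_{j+1}$ is a translation. Thus $\tau_t=\sigma_d\cdots\sigma_1$ is as required.
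\end{proof}

\subsection{Overview of the construction}

Let $T$ be an action on $(X,\mu)$ and let $P$ be a partition. Given $x,y\in X$ and $\pi\in\Adm(F_k)$, we say that $v\in F_k$ is \emph{matched} if $\pi$ is rigid at $v$ and $P(T^vx)=P(T^{\pi(v)}y)$. Define
\[
f_k(x,y)=\min_{\pi\in\Adm(F_k)}\frac{|\{v\in F_k\mid v\text{ is not matched}\}|}{k^d}
\quad\text{and}\quad
\varphi(P)=\inf_{k\geq1}\iint f_k\,d\mu\,d\mu.
\]
The value $f_k(x,y)$ depends only on the \emph{names} $(P(T^vx))_{v\in F_k}$ and $(P(T^vy))_{v\in F_k}$. We always choose minimizing permutations as functions of these names, so that they are measurable.

\begin{definition}
The action $T$ is \emph{alignable} if $\varphi(P)=0$ for every partition $P$.
\end{definition}

Alignable actions are ergodic: if $P$ is the indicator function of an invariant set $E$, then $f_k=1$ on $E\times(X\setminus E)$. Also, since $\pi$ permutes $F_k$, any two partitions $P,P'$ with values in the same set satisfy
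\begin{equation}\label{eq:continuity}
|\varphi(P)-\varphi(P')|\leq2\mu\{P\neq P'\}.
\end{equation}

We show in Section~\ref{sec:cost} that $f_k$ concentrates around $\varphi(P)$. Good matchings therefore only have to be found for a definite proportion of the pairs $(x,y)$, and this is how we prove in Section~\ref{sec:examples} that the actions in Theorem~\ref{TheoremA} are alignable. In Sections~\ref{sec:labels} and~\ref{sec:conclusion} we rearrange an arbitrary free alignable action into $O$. At each stage we match every column of a large tower with one reference name, and we slide the blocks of the previous stage onto a common grid.

\subsection{Estimates for the matching cost}\label{sec:cost}

The first estimate expresses that a matching can be improved wherever it is rigid.

\begin{lemma}\label{lem:refine}
Let $\pi\in\Adm(F_k)$ and $j\geq1$. Let $V$ be a set of points $b$ such that $b+F_j\subset F_k$ and $\pi$ is rigid on $b+F_j$. Then for all $x,y\in X$,
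\[
f_k(x,y)\leq\frac{|F_k\setminus V|}{k^d}+\frac1{k^d}\sum_{b\in V}f_j(T^bx,T^{\pi(b)}y).
\]
\end{lemma}

\begin{proof}
For $b\in V$, let $\rho_b\in\Adm(F_j)$ realize $f_j(T^bx,T^{\pi(b)}y)$. Fix a coset $\Lambda$ of $j\Z^d$. The cubes $b+F_j$, $b\in V\cap\Lambda$, are disjoint, so Lemma~\ref{lem:gluing} applies to $\pi\prod_{b\in V\cap\Lambda}\rho_b^{[b]}$. This permutation sends $b+u$ to $\pi(b)+\rho_b(u)$ for $u\in F_j$, and it matches $b+u$ whenever $\rho_b$ matches $u$. Therefore
\[
k^d\big(1-f_k(x,y)\big)\geq j^d\sum_{b\in V\cap\Lambda}\big(1-f_j(T^bx,T^{\pi(b)}y)\big).
\]
Averaging over the $j^d$ cosets gives the result.
\end{proof}

\begin{lemma}\label{lem:concentration}
Let $T$ be ergodic. There are measurable functions $w_k\geq0$ with $\int w_k\to0$ such that
\[
f_k(x,y)\leq\varphi(P)+w_k(x)+w_k(y)\quad\text{for all }x,y\in X.
\]
In particular, $f_k\to\varphi(P)$ in $L^1(\mu\otimes\mu)$.
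\end{lemma}

\begin{proof}
Fix $\varepsilon\in(0,1)$. It suffices to find such a function with $\int w_k\leq4\varepsilon$ for all large $k$. Choose $j$ with $\iint f_j\leq\varphi(P)+\varepsilon$ and put $h(x)=\int f_j(x,y)\,d\mu(y)$. There are only finitely many functions $f_j(x,\cdot)$, so for some $s$ the function
\[
r(y)=\max_{x\in X}\Big|\frac1{s^d}\sum_{t\in F_s}f_j(x,T^ty)-h(x)\Big|
\]
has integral at most $\varepsilon$, by the mean ergodic theorem.

Let $V$ be the set of $b$ such that $b+F_j$ lies in the $\varepsilon$-core of $F_k$. For large $k$ we have $|F_k\setminus V|\leq2\varepsilon k^d$, and Lemma~\ref{lem:corridor} provides $\tau_t$ for all $t\in F_s$. By Lemma~\ref{lem:refine} with $\pi=\tau_t$,
\[
f_k(x,y)\leq2\varepsilon+\frac1{k^d}\sum_{b\in F_k}f_j(T^bx,T^{b+t}y).
\]
Averaging over $t\in F_s$, we get $f_k(x,y)\leq2\varepsilon+A_kh(x)+A_kr(y)$. Hence
\[
w_k=2\varepsilon+\Big|A_kh-\int h\Big|+A_kr
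\]
satisfies the required inequality, and $\int w_k\leq4\varepsilon$ for large $k$.

It follows that $(f_k-\varphi(P))_+\to0$ in $L^1$. Since $\iint f_k\geq\varphi(P)$, the negative parts tend to zero as well.
\end{proof}

\subsection{Examples of alignable actions}\label{sec:examples}

\begin{lemma}\label{lem:localrank}
Actions of positive local rank are alignable.
\end{lemma}

\begin{proof}
Fix $P$ and $\varepsilon\in(0,1)$, and take $\delta$ from Lemma~\ref{lem:corridor}. Let $k$ be large and let $B$ be as in~\eqref{eq:localrank}. With $s=\lceil\delta k\rceil$, the set $E=\bigsqcup_{u\in F_s}T^uB$ has measure at least $a\delta^d$.

Let $x=T^ux_0$ and $y=T^{u'}y_0$, where $x_0,y_0\in B$ and $u,u'\in F_s$. The vectors $u$ and $u-u'$ have norm at most $\delta k$. For $v$ in the $\varepsilon$-core, the permutation $\pi=\tau_{u-u'}$ is rigid at $v$, and
\[
T^vx=T^{v+u}x_0,\qquad T^{\pi(v)}y=T^{v+u}y_0,\qquad v+u=\tau_u(v)\in F_k.
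\]
So~\eqref{eq:localrank} gives $f_k\leq3\varepsilon$ on $E\times E$. This set has measure at least $a^2\delta^{2d}$, and $k$ can be arbitrarily large. Lemma~\ref{lem:concentration} thus yields $\varphi(P)\leq3\varepsilon$.
\end{proof}

\begin{lemma}\label{lem:extension}
An ergodic compact group extension of an alignable action is alignable.
\end{lemma}

\begin{proof}
Let $\tilde T$ on $(X\times K,\tilde\mu)$ be such an extension of $T$, and let $\tilde P$ be a partition of $X\times K$. We write $\tilde f_k$ and $\tilde\varphi$ for the associated costs, and $\tilde w_k$ for the functions of Lemma~\ref{lem:concentration}. Fix $\varepsilon>0$. We prove that $\tilde\varphi\leq\varepsilon$.

The maps $R_u(x,g)=(x,gu)$ commute with $\tilde T$ and define a continuous action of $K$ on the measure algebra. So there is an open neighbourhood $U$ of the identity such that $\tilde\mu\{\tilde P\neq\tilde P\circ R_u\}\leq\varepsilon$ for all $u\in U$. Put $\alpha=m_K(U)>0$. Let $\eta>0$, choose $j$ with $\int\tilde w_j\leq\eta$, and set $\bar w(z)=\int_K\tilde w_j(z,g)\,dg$.

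Let $N(z,g)$ be the $\tilde P$-name of $(z,g)$ on $F_j$, and let $d_H$ be the normalized Hamming distance between names. The identity permutation shows that $\tilde f_j$ is bounded by the $d_H$-distance of the names. By the choice of $U$, the function
\[
p(z)=\int_U\int_Kd_H\big(N(z,g),N(z,gu)\big)\,dg\,du
\]
satisfies $\int p\leq\alpha\varepsilon$. The map $z\mapsto N(z,\cdot)$ is measurable with values in a separable $L^1$ space. Hence there are a partition $P$ of $X$ and a set $X_*$ with $\mu(X_*)\leq\eta$ such that
\[
\int_Kd_H\big(N(z,g),N(z',g)\big)\,dg\leq\eta\quad\text{whenever }z\notin X_*\text{ and }P(z)=P(z').
\]
For such $z$ and $z'$ we claim that
\begin{equation}\label{eq:fibre}
\iint_{K\times K}\tilde f_j\big((z,g),(z',g')\big)\,dg\,dg'\leq p(z)+\eta+(1-\alpha)\tilde\varphi+\bar w(z)+\bar w(z').
\end{equation}
Indeed, on the set where $g'\in gU$, the integrand is at most
\[
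d_H\big(N(z,g),N(z,g')\big)+d_H\big(N(z,g'),N(z',g')\big),
\]
which contributes at most $p(z)+\eta$. On the complement, which has measure $1-\alpha$, we use Lemma~\ref{lem:concentration}.

We now match the base points. Let $f_k$ be the cost associated with $T$ and $P$. Given $x,y\in X$, let $\pi\in\Adm(F_k)$ realize $f_k(x,y)$. Let $V$ be the set of $b$ such that $T^bx\notin X_*$ and $b+F_j$ consists of matched points of $F_k$. Then
\[
\frac{|F_k\setminus V|}{k^d}\leq\frac{dj}k+j^df_k(x,y)+A_k1_{X_*}(x).
\]
As $T$ is alignable, the integral of the right-hand side is at most $\eta+o(1)$ when $k\to\infty$, by Lemma~\ref{lem:concentration}.

Apply Lemma~\ref{lem:refine} to $\tilde T$ and the points $(x,g)$, $(y,g')$, with this $\pi$ and this $V$, and integrate over $g$ and $g'$. Neither $\pi$ nor $V$ depends on $(g,g')$. For each $b\in V$, the fibre coordinates of $\tilde T^b(x,g)$ and $\tilde T^{\pi(b)}(y,g')$ are therefore independent and Haar distributed, and~\eqref{eq:fibre} applies with $z=T^bx$ and $z'=T^{\pi(b)}y$. Since $\pi$ permutes $F_k$, we obtain
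\[
\iint_{K\times K}\tilde f_k\,dg\,dg'\leq\frac{|F_k\setminus V|}{k^d}+A_kp(x)+\eta+(1-\alpha)\tilde\varphi+A_k\bar w(x)+A_k\bar w(y).
\]
Integrating over $x,y$ and letting $k\to\infty$ gives $\tilde\varphi\leq(1-\alpha)\tilde\varphi+\alpha\varepsilon+4\eta$. As $\alpha$ does not depend on $\eta$, we conclude that $\tilde\varphi\leq\varepsilon$.
\end{proof}

\begin{lemma}\label{lem:distal}
Distal actions are alignable.
\end{lemma}

\begin{proof}
The one-point action is alignable. Alignability passes to factors, by pulling back partitions, and to countable inverse limits, by~\eqref{eq:continuity}. By Lemma~\ref{lem:extension}, it therefore passes to ergodic isometric extensions. We conclude by transfinite induction.
\end{proof}

\subsection{Definition of the labellings}\label{sec:labels}

Let $T$ be free and alignable, and let $(P_n)_{n\geq1}$ be a refining sequence of partitions generating the $\sigma$-algebra of $X$.

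A \emph{$(k,\eta)$-frame} consists of a cube $G=F_l$ with a core $G'$ for which $\tau_t\in\Adm(G)$ is defined for all $t\in F_k$, together with a base $B$ for $G$, such that the sets
\[
C=\{c\in k\Z^d\mid c+F_k\subset G'\},\qquad D=\bigsqcup_{c\in C}T^cB,\qquad Y=\bigsqcup_{v\in F_k^\circ}T^vD
\]
satisfy $\mu(Y)\geq1-\eta$. Frames exist as soon as $|F_k^\circ|>(1-\eta)k^d$: take an $\varepsilon$-core with $\varepsilon$ small and $l$ large, and apply the Rokhlin lemma. Note that $D$ is a base for $F_k$, and that replacing $B$ by a translate $T^aB$ gives another frame.

We construct by induction:
\begin{itemize}
\item powers of two $k_1<k_2<\cdots$;
\item a $(k_n,2^{-n})$-frame, with associated objects $l_n,G_n,B_n,C_n,D_n,Y_n$;
\item a measurable map $x\mapsto\lambda_{n,x}$ from $D_n$ to $\Adm(F_{k_n})$.
\end{itemize}
The sets $\{T^vx\mid v\in F_{k_n}\}$ with $x\in D_n$ are called \emph{$n$-tiles}. Their points receive the \emph{labels}
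\[
\ell_n(T^vx)=\lambda_{n,x}(v),
\]
and we set $\ell_n=0$ elsewhere. For $n=1$ we take $k_1$ large, any frame, and every $\lambda_{1,x}$ equal to the identity.

Assume that stage $n$ is complete. For $b\in\Z^d$, let $t(b)$ be the element of $F_{k_n}$ congruent to $-b$ modulo $k_n$. For $z\in B_n$, define
\[
\rho_{z,b}=\tau_{t(b)}\prod_{c\in C_n}(\lambda_{n,T^cz})^{[c]}.
\]
By Lemma~\ref{lem:gluing} we have $\rho_{z,b}\in\Adm(G_n)$, and
\begin{equation}\label{eq:rho}
\rho_{z,b}(c+v)=t(b)+c+\ell_n(T^{c+v}z)\quad\text{for }c\in C_n,\ v\in F_{k_n}.
\end{equation}
Let $P$ be the partition which records $P_{n+1}(z)$, whether $z\in B_n$, and, if so, the family $(\lambda_{n,T^cz})_{c\in C_n}$. Thus $\rho_{z,b}$ depends on $z$ only through $P(z)$. In what follows, $f_k$ refers to this partition.

Set $\eta=2^{-n-1}/(3|G_n|^2)$. By Lemma~\ref{lem:concentration}, we can choose a power of two $k=k_{n+1}>k_n$ and a point $y\in X$ with
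\[
|F_k^\circ|>(1-\eta)k^d,\qquad\frac{dl_n}k\leq\eta,\qquad\int f_k(x,y)\,d\mu(x)\leq\eta.
\]
Take a $(k,\eta)$-frame. Its sets $T^aD$, $a\in F_k$, are disjoint, so after translating the frame we may assume that
\begin{equation}\label{eq:basecost}
k^d\int_{D_{n+1}}f_k(x,y)\,d\mu(x)\leq\eta.
\end{equation}

For $x\in D_{n+1}$, let $\sigma_x\in\Adm(F_k)$ realize $f_k(x,y)$. Let $\mathcal B_x$ be the set of $b$ such that $T^bx\in B_n$ and $b+G_n$ consists of matched points of $F_k$. The cubes $b+G_n$, $b\in\mathcal B_x$, are disjoint because $B_n$ is a base for $G_n$, and $\sigma_x$ is rigid on each of them. By Lemma~\ref{lem:gluing},
\[
\lambda_{n+1,x}=\sigma_x\prod_{b\in\mathcal B_x}(\rho_{T^bx,\sigma_x(b)})^{[b]}
\]
belongs to $\Adm(F_k)$. This completes stage $n+1$. For later use, note that
\begin{equation}\label{eq:lambda}
\ell_{n+1}(T^{b+u}x)=\sigma_x(b)+\rho_{T^bx,\sigma_x(b)}(u)\quad\text{for }b\in\mathcal B_x,\ u\in G_n.
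\end{equation}

\begin{lemma}\label{lem:labels}
For every $n\geq1$ there is a set $W_n\subset Y_n$ with $\mu(W_n)\geq1-2^{1-n}$ such that:
\begin{enumerate}[label=(\roman*)]
\item\label{item:coherent} every $n$-tile meeting $W_n$ lies in an $(n+1)$-tile, and on this $n$-tile $\ell_{n+1}-\ell_n$ is a constant belonging to $k_n\Z^d$;
\item\label{item:code} on $W_n$, the partition $P_{n+1}$ is a function of $\ell_{n+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
With the notation above, let
\[
W_n=\{T^{b+c+v}x\mid x\in D_{n+1},\ b\in\mathcal B_x,\ c\in C_n,\ v\in F_{k_n}^\circ\}.
\]
Let $Z$ be the set of points which are \emph{not} of the form $T^bx$ with $x\in D_{n+1}$ and $b+G_n$ consisting of matched points of $F_k$. A point of $Z$ either lies in no $(n+1)$-tile, or has $b+G_n\not\subset F_k$, or has an unmatched point in $b+G_n$. By~\eqref{eq:basecost},
\[
\mu(Z)\leq\eta+\frac{dl_n}k+|G_n|\eta\leq3|G_n|\eta.
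\]
Since $Y_n\setminus W_n\subset\bigcup_{u\in G_n}T^uZ$, we get $\mu(W_n)\geq1-2^{-n}-3|G_n|^2\eta\geq1-2^{1-n}$.

By~\eqref{eq:rho} and~\eqref{eq:lambda}, on the $n$-tile with base point $T^{b+c}x$ we have
\[
\ell_{n+1}-\ell_n=\sigma_x(b)+t(\sigma_x(b))+c\in k_n\Z^d.
\]
This proves~\ref{item:coherent}.

For~\ref{item:code}, consider the permutation $\rho=\prod_{b'}(\rho_{T^{b'}y,b'})^{[b']}$ of $\Z^d$, where $b'$ ranges over all points with $T^{b'}y\in B_n$. Its factors have disjoint supports, and it does not depend on $x$. Let $z=T^{b+u}x\in W_n$, with $b\in\mathcal B_x$ and $u\in G_n$, and put $b'=\sigma_x(b)$. As $b$ is matched, $P(T^bx)=P(T^{b'}y)$, so~\eqref{eq:lambda} reads $\ell_{n+1}(z)=\rho(b'+u)$. As $b+u$ is matched,
\[
P_{n+1}(z)=P_{n+1}(T^{b'+u}y)=P_{n+1}\big(T^{\rho^{-1}(\ell_{n+1}(z))}y\big).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{TheoremA}}\label{sec:conclusion}

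\begin{theorem}\label{thm:odometer}
Every free alignable action has a rearrangement isomorphic to $O$.
\end{theorem}

\begin{proof}
We use the objects of Section~\ref{sec:labels}. Define an automorphism $\theta_n$ by
\[
\theta_n(T^vx)=T^{\lambda_{n,x}(v)}x\quad\text{for }x\in D_n,\ v\in F_{k_n},
\]
and as the identity outside the $n$-tiles. It is $16$-bi-Lipschitz on each orbit by Lemma~\ref{lem:gluing}, so $S_n=\theta_n^{-1}T\theta_n$ is a rearrangement of $T$.

Let $|e|\leq1$. If $z\in Y_n$, then $\ell_n(z)\in F_{k_n}^\circ$, and $S_n^ez$ is the point of the same $n$-tile with label $\ell_n(z)+e$. If moreover $z\in W_n$, then by Lemma~\ref{lem:labels}\ref{item:coherent} this point lies in the $(n+1)$-tile of $z$, where it has label $\ell_{n+1}(z)+e$. It is therefore equal to $S_{n+1}^ez$. Thus $\Delta(S_n,S_{n+1})\leq2^{1-n}$, and Lemma~\ref{lem:limit} provides a limit rearrangement $S$.

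Almost every $z$ lies in $W_n$ for all large $n$, and then $\ell_{n+1}(z)\equiv\ell_n(z)\bmod k_n$. So $\ell_n(z)$ converges to some $\ell(z)\in\Z_2^d$. For all large $n$ we have
\[
\ell_n(S^ez)=\ell_n(S_n^ez)=\ell_n(z)+e,
\]
whence $\ell(S^ez)=\ell(z)+e$. It follows that $\ell_*\mu$ is the Haar measure and that $\ell$ is a factor map from $S$ to $O$.

On $\bigcap_{j\geq n}W_j$, the label $\ell_{n+1}$ is the representative in $F_{k_{n+1}}$ of $\ell$ modulo $k_{n+1}$. By Lemma~\ref{lem:labels}\ref{item:code}, the partition $P_{n+1}$ thus agrees with a function of $\ell$ outside a set of measure at most $2^{2-n}$. Since the sequence $(P_n)$ is refining and generating, $\ell$ generates the $\sigma$-algebra of $X$ up to null sets. Hence $\ell$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremA}]
Both actions are alignable by Lemmas~\ref{lem:localrank} and~\ref{lem:distal}. By Theorem~\ref{thm:odometer}, each is orbit equivalent to $O$ through a map which is $16$-bi-Lipschitz on almost every orbit. Composing, we get an orbit equivalence which is $256$-bi-Lipschitz on almost every orbit.
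\end{proof}

\section{Genericity of the class of odometers}\label{sec:Generic}

We use two standard facts about the Polish space of $\Z^d$-actions on a non-atomic standard probability space: the free actions form a $G_\delta$ set, and the conjugacy class of each free action is dense. See~\cite[Sections~10 and~13]{Kec}.

\begin{proof}[Proof of Theorem~\ref{TheoremB}]
Fix a refining generating sequence of partitions $(P_n)$. For the partition $P_n$, the quantity $\iint f_k$ is a fixed quadratic polynomial in the measures of the sets $\bigcap_{v\in F_k}T^{-v}P_n^{-1}(w_v)$, where $w$ ranges over words on $F_k$. It is therefore a continuous function of $T$. So $\varphi(P_n)$ is a non-negative upper semicontinuous function of $T$, and its zero set is $G_\delta$.

Coarsening a partition does not increase $\varphi$. Together with~\eqref{eq:continuity}, this shows that $T$ is alignable if and only if $\varphi(P_n)=0$ for all $n$. The free alignable actions thus form a $G_\delta$ set. This set contains the conjugacy class of $O$ by Lemma~\ref{lem:distal}, so it is dense. We conclude with Theorem~\ref{thm:odometer}.
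\end{proof}

\section{Products with Bernoulli shifts}\label{sec:Bernoulli}

Bernoulli shifts act by $(\beta^vx)(u)=x(u+v)$. We will use the following observation. Let $c$ be the cocycle of a rearrangement $S$ of an action $T$ on a space $Y$. Then
\[
(x,y)\mapsto(\beta^{c(v,y)}x,S^vy)
\]
is a rearrangement of $\beta\times T$, and it is isomorphic to $\beta\times S$ through
\begin{equation}\label{eq:reindex}
(x,y)\mapsto\big((x(c(v,y)))_{v\in\Z^d},\,y\big).
\end{equation}
Indeed, this map is equivariant by the cocycle identity, and for fixed $y$ it only permutes the coordinates of $x$.

\begin{theorem}\label{thm:absorption}
Every non-trivial Bernoulli shift $\beta$ has a rearrangement isomorphic to $\beta\times O$.
\end{theorem}

\begin{proof}
Bernoulli shifts of $\Z^d$ with the same entropy, finite or not, are isomorphic~\cite{OW87}. We may therefore take for $\beta$ the diagonal shift, denoted by $T$ in this proof, on a product $(X,\mu)=\prod_{n\geq1}(X_n,\mu_n)$ of non-trivial Bernoulli shifts with finite alphabets. For $z=(z_n)\in X$ we put $\xi_n(z)=z_n(0)$.

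\emph{Step 1: blocks.} We choose by induction a cube $G_n=F_{l_n}$, with a core for which $\tau_t$ is defined for all $t\in F_{2^n}$, a base $B_n\subset X$ for $G_n$ depending only on the coordinate $z_n$, and an integer $R_n\geq\max\{R_{n-1},l_n\}$, where $R_0=1$. The integer $R_n$ will be specified in Step~4, in terms of the cubes and bases of levels at most $n$.

An \emph{$n$-block} is a set $\{T^vz\mid v\in G_n\}$ with $z\in B_n$, and its core is the subset corresponding to the core of $G_n$. We put $p_n(T^vz)=v$ on this block, and $p_n=0$ outside the $n$-blocks. Using Lemma~\ref{lem:corridor} and the Rokhlin lemma in $X_n$, we arrange the following: outside a set of measure at most
\[
\varepsilon_n=2^{-n}(2R_{n-1}+1)^{-d-1},
\]
the ball $\{T^vz\mid|v|\leq R_{n-1}\}$ lies in the core of a single $n$-block.

Let $H_n$ be the set of $z$ whose ball of radius $R_n$ lies in the core of a single $m$-block for each $m>n$. Then $\mu(H_n)\geq1-2^{-n}$. Call an $n$-block \emph{active} if it lies in the core of a single $m$-block for each $m>n$. Every $n$-block meeting $H_n$ is active, so the cores of the active $n$-blocks cover a set of measure at least $1-2^{1-n}$.

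\emph{Step 2: the rearrangement.} On an active $n$-block with base point $z$, define
\[
\theta_n(T^vz)=T^{\tau_t(v)}z,\quad\text{where }t\in F_{2^n}\text{ and }t\equiv-p_{n+1}(z)\bmod2^n.
\]
Let $\theta_n$ be the identity elsewhere. The displacement of $\theta_n$ depends only on the coordinates of index at least $n$, and
\begin{equation}\label{eq:phase}
p_{n+1}\circ\theta_n\equiv p_n\bmod2^n\quad\text{on the cores of the active $n$-blocks.}
\end{equation}

Put $\Psi_{j,n}=\theta_n\cdots\theta_j$ and $S_{j,n}=\Psi_{j,n}^{-1}T\Psi_{j,n}$, an empty product being the identity. Suppose that $z$ lies in an active block of level less than $m$. Then $z$ is in the core of an $m$-block, so $\theta_m$ is rigid at $z$, and $\theta_mz$ lies in an active block of level at most $m$. By iteration, $\Psi_{j+1,n}$ is rigid on every active $j$-block. Lemma~\ref{lem:gluing} and a downward induction on $j$ now show that $\Psi_{j,n}$ is $16$-bi-Lipschitz on orbits. So $S_{j,n}$ is a rearrangement of $T$.

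If $\theta_{n+1}$ is rigid at $\Psi_{j,n}z$, then $S_{j,n+1}^ez=S_{j,n}^ez$ for $|e|\leq1$. Hence $\Delta(S_{j,n},S_{j,n+1})\leq\varepsilon_{n+1}$, and $S_{j,n}$ converges to a rearrangement $S_j$ by Lemma~\ref{lem:limit}. By~\eqref{eq:phase} and the Borel--Cantelli lemma, the limit
\[
q_j=\lim_{n\to\infty}p_{n+1}\circ\Psi_{j,n}
\]
exists in $\Z_2^d$ almost everywhere, and $q_j\equiv p_{n+1}\circ\Psi_{j,n}\bmod2^n$ outside a set of measure at most $2^{1-n}$. For almost every $z$, for $|e|\leq1$ and for all large $n$,
\[
p_{n+1}(\Psi_{j,n}S_j^ez)=p_{n+1}(T^e\Psi_{j,n}z)=p_{n+1}(\Psi_{j,n}z)+e.
\]
So $q_j$ is a factor map from $S_j$ to $O$. Both $q_j$ and the cocycle of $S_j$ depend only on the coordinates of index at least $j$. Moreover $S_j=\theta_j^{-1}S_{j+1}\theta_j$ and $q_j=q_{j+1}\circ\theta_j$.

\emph{Step 3: a factor map onto $\beta\times O$.} Define $\Xi_j\colon X\to\prod_{i\geq j}X_i\times\Z_2^d$ by
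\[
\Xi_j(z)=\Big(\big((\xi_i(\Psi_{j,i}S_j^vz))_{v\in\Z^d}\big)_{i\geq j},\ q_j(z)\Big).
\]
This map is equivariant for $S_j$, it depends only on the coordinates of index at least $j$, and
\begin{equation}\label{eq:recursion}
\Xi_j(\theta_j^{-1}z)=\Big(\big(\xi_j(S_{j+1}^vz)\big)_{v\in\Z^d},\ \Xi_{j+1}(z)\Big).
\end{equation}
Once the coordinates of index greater than $j$ are fixed, the first entry on the right is obtained by permuting the entries of $z_j$, as in~\eqref{eq:reindex}. So it has law $\mu_j$ and is independent of $\Xi_{j+1}(z)$. Applying this for $j=1,\dots,n$, we see that the first $n$ components of $\Xi_1$ and its last component are independent, with laws $\mu_1,\dots,\mu_n$ and Haar measure. Thus $\Xi_1$ is a factor map from $S_1$ to $\beta\times O$.

\emph{Step 4: injectivity.} We compare $\Xi_1$ with a truncated model. Let
\[
X^{(n)}=X_1\times\dots\times X_n\times(\Z^d/2^n\Z^d),
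\]
with the product measure and the diagonal action, which is by addition on the last factor. Carry out the construction of $\theta_1,\dots,\theta_n$ in $X^{(n)}$, with the last coordinate in place of $p_{n+1}$, and with only the levels $m\leq n$ taken into account in the definition of active blocks. Define $\Xi_j^{(n)}$ by the formula for $\Xi_j$, restricted to $i\leq n$, with $S_{j,n}$ in place of $S_j$ and $p_{n+1}\circ\Psi_{j,n}$ in place of $q_j$.

These maps satisfy the analogue of~\eqref{eq:recursion}, and $\Xi_{n+1}^{(n)}$ is the last coordinate. By downward induction on $j$, the map $\Xi_j^{(n)}$ determines the coordinates of index at least $j$. In particular $\Xi_1^{(n)}$ is injective.

Let $Q_n$ be the partition recording $z_i(v)$ for $i\leq n$ and $|v|\leq n$, defined on both $X$ and $X^{(n)}$. By the \emph{$r$-window} of $\Xi_1$ or $\Xi_1^{(n)}$ we mean the entries with $i\leq n$ and $|v|\leq r$, together with the last component modulo $2^n$. By injectivity, there is $r_n\geq R_{n-1}$ such that, on $X^{(n)}$, the partition $Q_n$ agrees with a function of the $r_n$-window of $\Xi_1^{(n)}$ outside a set of measure at most $2^{-n-nd}$. We set
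\[
R_n=r_n+4L_n,\quad\text{where }L_n=l_1+\dots+l_n.
\]
This choice involves only the levels at most $n$, as promised in Step~1.

Let $\pi_n(z)=(z_1,\dots,z_n,p_{n+1}(z)\bmod2^n)\in X^{(n)}$. Since $p_{n+1}$ is independent of $z_1,\dots,z_n$, the measure $(\pi_n)_*\mu$ has density at most $2^{nd}$. Consider the points $z\in X$ such that:
\begin{enumerate}[label=(\alph*)]
\item\label{item:a} $z\in H_n$;
\item\label{item:b} $S_1^vz=S_{1,n}^vz$ whenever $|v|\leq r_n$;
\item\label{item:c} $q_1(z)\equiv p_{n+1}(\Psi_{1,n}z)\bmod2^n$.
\end{enumerate}
By~\eqref{eq:Delta}, condition~\ref{item:b} fails on a set of measure at most $r_n(2r_n+1)^d\sum_{m>n}\varepsilon_m\leq2^{-n}$. So all three conditions hold outside a set of measure at most $4\cdot2^{-n}$.

For such a point, \ref{item:b} and~\ref{item:c} show that the $r_n$-window of $\Xi_1(z)$ is read at the points $\Psi_{1,i}\Psi_{1,n}^{-1}T^v\Psi_{1,n}z$ with $i\leq n$ and $|v|\leq r_n$. Each $\theta_i$ moves points by at most $l_i$. All intermediate points therefore lie within distance $r_n+3L_n$ of $z$, and the blocks of level at most $n$ containing them lie within distance $R_n$. By~\ref{item:a}, we have $\pi_n(T^uz)=T^u\pi_n(z)$ for $|u|\leq R_n$, and each of these blocks is active in $X$ if and only if the corresponding block is active in the model. So $\Xi_1(z)$ and $\Xi_1^{(n)}(\pi_n(z))$ have the same $r_n$-window.

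It follows that $Q_n$ agrees with a function of $\Xi_1$ outside a subset of $X$ of measure at most $5\cdot2^{-n}$. As the sequence $(Q_n)$ is refining and generating, $\Xi_1$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremC}]
By Lemmas~\ref{lem:localrank} and~\ref{lem:distal} and Theorem~\ref{thm:odometer}, the action $T$ has a rearrangement isomorphic to $O$. By~\eqref{eq:reindex}, $\beta\times T$ is then boundedly orbit equivalent to $\beta\times O$, and hence to $\beta$ by Theorem~\ref{thm:absorption}.

Boundedly orbit equivalent free ergodic $\Z^d$-actions have the same entropy~\cite{Aus}. In particular $T$ has entropy zero, and $T\times\beta$ has the entropy of $\beta$. Conversely, consider two actions of the stated forms with the same entropy. If this entropy is zero, Theorem~\ref{TheoremA} applies. If it is positive, the two actions are boundedly orbit equivalent to Bernoulli shifts of equal entropy, and these are isomorphic~\cite{OW87}.
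\end{proof}

\begin{thebibliography}{99}

\bibitem{Aus} T.~Austin, Behaviour of entropy under bounded and integrable orbit equivalence, \emph{Geom. Funct. Anal.} 26 (2016), 1483--1525.

\bibitem{Bel} R.~M.~Belinskaya, Partitions of Lebesgue space in trajectories defined by ergodic automorphisms, \emph{Funct. Anal. Appl.} 2 (1968), 190--199.

\bibitem{CP} C.~Correia and S.~Petrakos, Quantitative orbit equivalence for rank-one systems, arXiv:2609.24820.

\bibitem{DKLMT} T.~Delabie, J.~Koivisto, F.~Le~Ma\^itre and R.~Tessera, Quantitative measure equivalence between amenable groups, \emph{Ann. H. Lebesgue} 5 (2022), 1417--1487.

\bibitem{Dye} H.~A.~Dye, On groups of measure preserving transformations.~I, \emph{Amer. J. Math.} 81 (1959), 119--159.

\bibitem{Fel} J.~Feldman, New $K$-automorphisms and a problem of Kakutani, \emph{Israel J. Math.} 24 (1976), 16--38.

\bibitem{FN} J.~Feldman and D.~Nadler, Reparametrization of $n$-flows of zero entropy, \emph{Trans. Amer. Math. Soc.} 256 (1979), 289--304; correction, ibid. 264 (1981), 583--585.

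\bibitem{FF} A.~Fieldsteel and N.~A.~Friedman, Restricted orbit changes of ergodic $\Z^d$-actions to achieve mixing and completely positive entropy, \emph{Ergodic Theory Dynam. Systems} 6 (1986), 505--528.

\bibitem{Gla} E.~Glasner, \emph{Ergodic theory via joinings}, Math. Surveys Monogr. 101, Amer. Math. Soc., 2003.

\bibitem{Jiao} C.-H.~Jiao, Sharp iterated-logarithmic thresholds for quantitative measure and orbit equivalence between integer lattices, arXiv:2609.15816.

\bibitem{JS1} A.~S.~A.~Johnson and A.~A.~\c{S}ahin, Rank one and loosely Bernoulli actions in $\Z^d$, \emph{Ergodic Theory Dynam. Systems} 18 (1998), 1159--1172.

\bibitem{JS2} A.~S.~A.~Johnson and A.~A.~\c{S}ahin, Finite rank $\Z^d$ actions and the loosely Bernoulli property, \emph{New York J. Math.} 3A (1998), 125--134.

\bibitem{JS3} A.~S.~A.~Johnson and A.~A.~\c{S}ahin, Isometric extensions of zero entropy $\Z^d$ loosely Bernoulli transformations, \emph{Trans. Amer. Math. Soc.} 352 (2000), 1329--1343.

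\bibitem{dJR} A.~del~Junco and D.~J.~Rudolph, Kakutani equivalence of ergodic $\Z^n$ actions, \emph{Ergodic Theory Dynam. Systems} 4 (1984), 89--104.

\bibitem{KKVW} A.~Kanigowski, P.~Kunde, K.~Vinhage and D.~Wei, Kakutani equivalence of higher rank unipotent abelian actions~I, arXiv:2611.25318.

\bibitem{Kat} A.~B.~Katok, Monotone equivalence in ergodic theory, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 41 (1977), 104--157.

\bibitem{Kec} A.~S.~Kechris, \emph{Global aspects of ergodic group actions}, Math. Surveys Monogr. 160, Amer. Math. Soc., 2010.

\bibitem{NP} P.~Naryshkin and S.~Petrakos, Quantitative orbit equivalence for $\Z$-odometers, arXiv:2510.16749.

\bibitem{ORW} D.~S.~Ornstein, D.~J.~Rudolph and B.~Weiss, Equivalence of measure preserving transformations, \emph{Mem. Amer. Math. Soc.} 37 (1982), no.~262.

\bibitem{OW80} D.~S.~Ornstein and B.~Weiss, Ergodic theory of amenable group actions.~I. The Rohlin lemma, \emph{Bull. Amer. Math. Soc. (N.S.)} 2 (1980), 161--164.

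\bibitem{OW87} D.~S.~Ornstein and B.~Weiss, Entropy and isomorphism theorems for actions of amenable groups, \emph{J. Analyse Math.} 48 (1987), 1--141.

\bibitem{Zim} R.~J.~Zimmer, Extensions of ergodic group actions, \emph{Illinois J. Math.} 20 (1976), 373--409.

\end{thebibliography}

\end{document}
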